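\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\p}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fV}{\mathfrak V}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ob}{Ob}

\begin{document}

\title{One-cycles on Fano varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
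The Chow group of 1-cycles of a smooth, separably rationally connected Fano variety over a finite field is finitely generated. The same holds for fibrations in such varieties over the line, if the total space is smooth and every fiber is reduced with ample anticanonical class. Hence the group of degree 0 zero-cycles on the generic fiber is finite. There is no restriction on the dimension or the characteristic $p$, and the $p$-primary torsion is included.
\end{abstract}

\maketitle

Let $X$ be a smooth, projective variety over a finite field $\F$. The Chow group form of Bass's conjecture predicts that the groups $\CH_i(X)$ are finitely generated. This is known for divisors, and for 0-cycles by \cite{KaS}. For 1-cycles on a rationally connected variety, a decomposition of the diagonal gives finite generation up to a group of finite exponent. We show that this last group is finite for Fano varieties.

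We write \emph{src} for geometrically separably rationally connected.

\begin{thm}\label{fano.thm}
Let $X$ be a smooth, projective, src Fano variety over a finite field. Then $\CH_1(X)$ is finitely generated.
\end{thm}

The application to global fields needs a relative version.

\begin{defn}\label{fib.defn}
In this paper a \emph{Fano fibration} is a surjective morphism $\pi:X\to\p^1$ from a smooth, projective variety such that
\begin{enumerate}
\item $-K_X$ is $\pi$-ample,
\item the generic fiber is smooth, src and positive dimensional, and
\item all geometric fibers are reduced.
\end{enumerate}
The special fibers may be singular or reducible.
\end{defn}

\begin{thm}\label{fib.thm}
Let $\pi:X\to \p^1$ be a Fano fibration over a finite field. Then $\CH_1(X)$ is finitely generated.
\end{thm}

For a rationally connected variety $V$ over a global field, the group $A_0(V)$ of degree 0 zero-cycles modulo rational equivalence is expected to be finite; see Colliot-Th\'el\`ene's survey \cite{CT95}.

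\begin{cor}\label{a0.cor}
Let $V/\F(t)$ be the generic fiber of a Fano fibration over a finite field $\F$. Then $A_0(V)$ is finite.
\end{cor}

\begin{exmp}
Let $X\subset\p^1\times\p^N$ be a smooth divisor of bidegree $(e,d)$, where $2\leq d\leq N$. A multiple component of a fiber would contain a singular point of $X$, so the fibers are reduced. Thus Corollary~\ref{a0.cor} applies whenever the generic fiber is smooth and src. This includes the index 1 case $d=N$.
\end{exmp}

\begin{rem}
We do not prove these conjectures for all rationally connected varieties. In Corollary~\ref{a0.cor} the proof uses that the base is $\p^1$, and that $-K_X$ is ample on the singular fibers too. It gives nothing over number fields.
\end{rem}

\begin{say}[Earlier work]
Finiteness theorems for $A_0$ of rational surfaces are due to Bloch \cite{Bl} and Colliot-Th\'el\`ene \cite{CT83}. Over finite fields, the torsion of $\CH^2$ is finite by \cite{CSS}, which covers our theorems for $\dim X\leq 3$. These arguments use $K_2$, and are special to codimension 2.

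In higher dimensions, rational curves generate $\CH_1$ of an src variety over an algebraically closed field \cite{TZ}. Let $B_1$ denote 1-cycles modulo algebraic equivalence. Koll\'ar and Tian \cite[Thm.7]{KT} prove that, for $X$ smooth, projective and src over a finite field,
\[
B_1(X)\cong B_1(X_{\bar\F})^{\operatorname{Gal}(\bar\F/\F)}.
\tag{\thethm.1}\label{kt.eq}
\]
Building on \cite{Ti}, Tian and Xu \cite{TX} prove for $\ell\neq p$ that the $\ell$-adic cycle map for 1-cycles is surjective, and that the geometric $\ell$-primary Griffiths group vanishes. These results leave open the finiteness of the algebraically trivial part of $\CH_1(X)$, which is the main point here.
\end{say}

\begin{say}[Steps of the proof]
We need to show that there are only finitely many characters $\chi:\CH_1(X)\to\mathbb Z/\ell$ for each prime $\ell$, including $\ell=p$.

By class field theory, $\chi$ gives a $\mathbb Z/\ell$-torsor on every \emph{smooth} family of curves in $X$; see Section~\ref{cft.sec}. We aim to trivialize these torsors over $\bar\F$ by breaking the curves. However, broken curves are usually singular points of the moduli space, where class field theory gives no torsor.

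Attaching rational teeth makes any curve unobstructed. In Section~\ref{glue.sec} we define the torsor at an arbitrary curve as the torsor of a comb minus the torsors of its teeth. Independence of the teeth comes from the irreducibility statements of Section~\ref{good.sec}.

The ampleness of $-K_X$ enters in Section~\ref{conn.sec}. For certain spaces of curves of genus $\leq 1$ and large degree, the reducible curves form a connected subset of every connected, finite \'etale cover. So trivializations in low degrees propagate to all degrees. In Section~\ref{triv.sec} we reach the other curves by degenerating both the curve and its map to $\p^1$.

Combs come from \cite{KMM,GHS}, and degenerating the map to $\p^1$ from \cite{GHS,TZ}. Adding tails in order to move curves into one smooth component, and attaching all Galois conjugates of a tail, follow \cite{Ko99,KT}. Sums of components of spaces of free curves are studied in \cite{LT}.
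\end{say}

\section{Notation and definitions}

\begin{say}[Conventions]\label{conv.say}
Fix a Fano fibration $\pi:X\to\p^1$ over $\F$ and an embedding $X\subset\p^r$. Set $n=\dim X$ and $k=\bar\F$. Unless another field is specified, we work over $k$. The \emph{horizontal degree} of a curve is its degree over $\p^1$.

Fix a prime $\ell$, possibly equal to $p$, and set $\Lambda=\mathbb Z/\ell$. A \emph{torsor} is an \'etale $\Lambda$-torsor. We write the product of torsors additively. Two standard facts are used repeatedly.

(\ref{conv.say}.1) An irreducible, normal stack over a field $K$ is geometrically irreducible if it receives a $K$-morphism from a geometrically irreducible $K$-scheme.

(\ref{conv.say}.2) Let $Y\to S$ be a dominant morphism of irreducible, normal stacks with geometrically irreducible generic fiber. A torsor on $S$ that becomes trivial on $Y$ is trivial. If $S$ is a scheme, a torsor on $Y$ that is trivial on the geometric generic fiber is a pull-back over the generic point of $S$.
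\end{say}

\begin{say}[Rational curves]\label{rat.say}
We use the following known results.

(\ref{rat.say}.1) Let $\Gamma$ be a smooth, projective curve and $Y\to\Gamma$ a smooth, quasi-projective morphism whose general fibers are projective and src. Given a section $s$, some comb with handle $s$ and very free teeth in the fibers deforms to a section $s'$ such that $H^1(\Gamma,s'^*T_{Y/\Gamma}(-D))=0$ for every effective $D$ of degree $\leq2$. See \cite[II.7, IV.6]{Ko96} and \cite[Sec.2]{GHS}.

(\ref{rat.say}.2) By \cite{dJS}, $\pi$ has a section. By (\ref{rat.say}.1) it has a very free section, so $X$ is src. Fix a point $x\in X(k)$ on such a section.

(\ref{rat.say}.3) There is an irreducible component $W$ of the scheme of very free maps $w:\p^1\to X$ with $w(0)=x$, such that $w\mapsto w(\infty)$ is a smooth surjection $W\to X$ with geometrically integral generic fiber \cite[Prop.3.2]{TX}. Such families originate in \cite{Ko00}.

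In particular, every torsor on $X$ is trivial. Indeed, its pull-backs to $W$ by $w(\infty)$ and by $w(0)$ are isomorphic, and (\ref{conv.say}.2) applies.
\end{say}

\begin{say}[Gluing maps]
Let $\fM$ be the stack of all maps $f:C\to X$ from connected, projective, nodal curves. Let $\cC\to\fM$ be the universal curve and $\cC\to X$ the evaluation.

A point $(f,q)\in\cC$ gives a map with a smooth marked point: if $q$ is a node, we insert a contracted $\p^1$ there to carry the marking \cite{Kn}. Identifying the marked points gives the \emph{gluing morphism}
\[
\cC\times_X\cC\to\fM,\qquad \bigl((f,q),(f',q')\bigr)\mapsto f\vee f'.
\]
Marking two points on $f_2$, again inserting contracted components as needed, we get \emph{chains} $(f_1\vee f_2)\vee f_3=f_1\vee(f_2\vee f_3)$.
\end{say}

\begin{defn}\label{free.defn}
For $f:C\to X$ and a finite set $D$ of smooth points, put
\[
\Ob(f,D)=\ker\bigl[H^0(C,f^*\Omega_X\otimes\omega_C(D))\to H^0(C,\Omega_C\otimes\omega_C(D))\bigr].
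\]
This is Serre dual to the obstruction space $\operatorname{Ext}^2([f^*\Omega_X\to\Omega_C],\cO_C(-D))$. If it vanishes, then the stack of pointed maps is smooth over $X^{|D|}$ at $(f,D)$.

We call $f$ \emph{free} if it is stable and $\Ob(f,q)=0$ for every $q\in C$. (At a node we first insert a $\p^1$.) This is an open condition, and it holds for nonconstant free rational curves in the usual sense.

A \emph{free component} is a connected component $\alpha$ of the stack of free maps. Let $\alpha_m$ be the stack of $m$-pointed stable maps lying over $\alpha$. Thus $\alpha$ is smooth, $\alpha_1=\cC|_\alpha$, and $\alpha_1\to X$ is smooth. Since $\alpha_1$ is smooth, the general curve in $\alpha$ is smooth. So every $\alpha_m$ is irreducible.
\end{defn}

\section{Good components}\label{good.sec}

\begin{lem}\label{glue.free.lem}
Gluing two free maps at smooth points gives a free map. So does attaching three free maps, at smooth points, to a contracted $\p^1$. Attaching a free map at smooth points away from $D$ preserves the vanishing of $\Ob(f,D)$.
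\end{lem}

\begin{proof}
Take an element of the relevant $\Ob$. On a free piece that does not contain a marking, it has a pole at the attaching point only, hence it vanishes there. A contracted rational tree carries no nonzero section with at most one simple pole. On the remaining piece the only poles are at the markings, so it vanishes there too.
\end{proof}

\begin{defn}\label{good.defn}
A \emph{hook} consists of $w,w'\in W$, glued at their points $0$. We attach it to other curves at the point $\infty$ of $w$. By (\ref{rat.say}.3) this can be done at any smooth point of any curve.

A free component is \emph{good} if it contains a free map with a hook attached. Its members are the \emph{good maps}. They form an open substack $\fG\subset\fM$, whose set of components we denote by $\Pi$.

Varying $w'$ and marking its point $\infty$ gives an $X$-morphism $W\to\alpha_1$. So, for good $\alpha$, the morphism $\alpha_1\to X$ is surjective, already on the smooth points of the curves. Its generic fiber is geometrically irreducible by (\ref{conv.say}.1).
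\end{defn}

\begin{say}[Adding components]\label{add.say}
Let $\alpha$ be good and $\beta$ free. Then $\alpha_1\times_X\beta_1$ is smooth over $\beta_1$ with geometrically irreducible generic fiber, hence irreducible. Let $S_{\alpha\beta}$ be its dense, open substack where the glued map is free. It maps to a single free component, denoted by $\alpha+\beta$.

This component is good. Indeed, $\alpha$ contains some $b\vee h$, where $h$ is a hook and $b$ lies in a free component $\delta$. Since $\delta_1\times_XW\times W$ is irreducible, $\alpha$ contains all such maps with $b\in\delta$. Choose $b\in\delta$ and $c\in\beta$ through a general point of $X$. Then $(b\vee c)\vee h$ lies in $\alpha+\beta$.

Chains show that addition is associative. In particular, $\Pi$ is a commutative semigroup.
\end{say}

A \emph{tooth} is a good map of genus 0, attached by a smooth point to a smooth point of the handle. The next lemma holds over any algebraically closed extension of $k$.

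\begin{lem}\label{teeth.lem}
Let $f:C\to X$ be a point of $\fM$. Let $C'\subset C$ be a nonempty subcurve such that the other components form disjoint, contracted rational trees, each of whose components contains at least 3 nodes of $C$. Let $D\subset C'$ be a finite set of smooth points of $C$.

Then one can attach teeth to $C'$, away from any given finite set, to get a good map $f^+$ with $\Ob(f^+,D)=0$.
\end{lem}

\begin{proof}
Through every $y\in X$ there is a rational curve $u$ such that $u^*T_X(-2)$ is globally generated. Deforming it with $y$ fixed and adding a hook, we get teeth through $y$ whose tangent vectors span $T_yX$.

Let $\bar C$ be the normalization of a component of $C'$, let $R\subset\bar C$ be the preimage of $D$ and of the nodes, and let $A$ be very ample on $\bar C$. Attach teeth at points $q_i$, with tangent vectors $v_i$, such that the functionals $\xi\mapsto \xi(q_i)(v_i)$ on
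\[
H^0\bigl(\bar C,f^*\Omega_X\otimes\omega_{\bar C}(R)\otimes A\bigr)
\]
have no common kernel, even after omitting any one of them. Do this for every component of $C'$.

Let $\xi$ be in $\Ob(f^+,D)$, or in $\Ob(f^+,q)$ for some $q$. It vanishes on each tooth that does not contain $q$. At the node $(st=0)$ of such a tooth, with $s$ a coordinate on the handle, write $\xi=s\eta\otimes ds/s$. The image of $s\eta$ in the sheaf of differentials is 0. Its coefficient on the torsion element $s\,dt$ is $\eta(q_i)(v_i)$. So $\xi|_{\bar C}$ is regular at $q_i$ and kills $v_i$, for all but at most one $i$.

Outside $R$, the section $\xi|_{\bar C}$ has at most one pole, which is simple. Multiplying by a section of $A$ that vanishes there shows that $\xi|_{\bar C}=0$. Then $\xi$ vanishes on the contracted trees and on the remaining tooth, as in (\ref{glue.free.lem}). Thus $f^+$ is free. One more tooth makes it good by (\ref{add.say}).
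\end{proof}

\begin{say}[Systems of teeth]\label{system.say}
A \emph{system of teeth} for a family $T\to\fM$ is a finite set of families of teeth, attached along disjoint sections, such that the resulting combs are good. Systems exist \'etale locally on $T$, since $\fG$ is open and the evaluations $\alpha_1\to X$ are smooth. Locally, they can be chosen disjoint from any finite number of given systems. Adding teeth to a system gives a system.
\end{say}

\begin{prop}\label{genus.prop}
If $\alpha,\alpha'\in\Pi$ have the same genus, then $\alpha+\beta=\alpha'+\beta'$ for some $\beta,\beta'\in\Pi$ of genus 0.
\end{prop}

\begin{proof}
Write $\alpha\approx\alpha'$ for this equivalence relation. For $f\in\fM(k)$ let $[f]\in\Pi/{\approx}$ be the class of $f$ with a system of teeth. By (\ref{system.say}), $[f]$ is well defined, locally constant on $\fM$, and unchanged by attaching genus 0 maps. The constant maps of genus $g$ form a connected family. So it is enough to show that every $[f]$ is the class of a constant map. We may assume that $g\geq1$ and that $f$ is a general member of a good component.

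Applying (\ref{rat.say}.1) to $X\times C\to C$, we may assume that $H^1(C,f^*T_X)=0$. Mark two points. The irreducible component of $\Mb_{g,2}(X,\deg f)$ through $f$ is proper and dominates $\Mb_{g,2}$. Hence we can deform $f$ to the union of two genus 0 maps $a$ and $b$, glued along a set $D$ of $g+1$ points.

Using (\ref{teeth.lem}), make $a$ and $b$ good, with $\Ob(a,D)=\Ob(b,D)=0$. Attach to each a member of the component of the other, and then $g+1$ hooks. Now $a$ and $b$ lie in the same component $\gamma$.

Let $G\subset\gamma_{g+1}$ be the smooth, open substack where the markings are distinct smooth points of the unpointed curve. Marking the free ends of the hooks gives $W^{g+1}\to G$. Thus the generic fiber of $G\to X^{g+1}$ is geometrically irreducible. If $G^\circ$ is the smooth locus of this morphism, then $G^\circ\times_{X^{g+1}}G^\circ$ is irreducible. It contains $(a,b)$ and $(a,a)$, so we may assume that $b=a$.

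Finally, move all the points of $D$ onto one contracted component, simultaneously on both copies of $a$. The glued map becomes a constant map of genus $g$ with two rational trees attached.
\end{proof}

\section{Torsors from characters}\label{cft.sec}

Fix a character $\chi:\CH_1(X_\F)\to\Lambda$.

\begin{say}[Smooth families]\label{cft.say}
Let $T$ be a smooth variety over $\F$. We use tame class field theory in the following form; see \cite[Sec.8]{KeS}, which builds on \cite{SS,Wi}. Evaluation on Frobenius elements identifies the tame classes in $H^1(T,\Lambda)$ with those characters of the group of 0-cycles that kill the image of $\operatorname{div}\phi$, whenever $\Gamma\to T$ is a finite map from a normal curve and $\phi$ equals 1 at the points at infinity of $\Gamma$. This includes $\ell=p$.

For $\zeta\in\CH^{n-1}(T\times X)$, the character $t\mapsto\chi(\zeta_*[t])$ satisfies this condition, because $\zeta|_{\Gamma\times X}$ extends over the smooth compactification of $\Gamma$. We get a class
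\[
\cL(\zeta)\in H^1(T,\Lambda).
\]
By Chebotarev's theorem it is additive in $\chi$ and $\zeta$, and commutes with pull-backs and finite \'etale push-forwards.

Passing to the limit over finite extensions of $\F$ defines $\cL(\zeta)$ for smooth $k$-varieties. Over $k$, it is trivial for a constant family of cycles.
\end{say}

\begin{lem}\label{L.lem}
There is a torsor $\cL$ on $\fG$, whose class is additive in $\chi$, such that
\begin{enumerate}
\item its pull-back to any smooth variety is the class of the corresponding family of cycles,
\item $\cL(f)+\cL(f')\cong\cL(f\vee f')$ on $S_{\alpha\beta}$, for $\alpha,\beta\in\Pi$, and
\item involutions of good maps act trivially on the fibers of $\cL$.
\end{enumerate}
If $\alpha,\beta\in\Pi$ and $\cL$ is trivial on $\alpha+\beta$, then it is trivial on $\alpha$.
\end{lem}

\begin{proof}
The stack of free maps of given genus and degree is a quotient $[H/\mathrm{GL}_N]$ of a smooth $\F$-scheme. The two pull-backs to $H\times\mathrm{GL}_N$ of the class (\ref{cft.say}) agree. Since $\mathrm{GL}_N$ is connected, the class descends uniquely to the stack. Points over finite fields lift to $H$, so their Frobenius values are given by $\chi$.

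Comparing Frobenius values gives (1) and (2). Twisting a map over a finite field by an involution changes the Frobenius value by the action of that involution, but does not change the cycle. This gives (3).

Assume that $\cL$ is trivial on $\alpha+\beta$. By (2), $\cL(f)+\cL(f')$ is trivial on $S_{\alpha\beta}$, hence on the smooth stack $\alpha_1\times_X\beta_1$. So $\cL$ is trivial on the geometric generic fiber of $\alpha_1\to X$, and is generically pulled back from a torsor over $k(X)$. That torsor is unramified on $X$ since $\alpha_1\to X$ is a smooth surjection, hence trivial by (\ref{rat.say}). Thus $\cL$ is trivial on $\alpha_1$, and so on $\alpha$.
\end{proof}

\begin{lem}\label{alg.lem}
If $\cL$ is trivial on $\fG$, then $\chi$ factors through $B_1(X_\F)$.
\end{lem}

\begin{proof}
It suffices to show that $\cL(\zeta)$ is trivial for every smooth $k$-variety $T$ and every $\zeta$. For then, on a connected, smooth $\F$-variety, the class (\ref{cft.say}) comes from the field of constants, and kills all 0-cycles of degree 0.

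We may shrink $T$ and make purely inseparable base changes. Let $K$ be the perfect closure of $k(T)$. By (\ref{cft.say}) and (\ref{L.lem}.1), it is enough to write $\zeta_K$ as an integral combination of norms of good maps defined over finite extensions of $K$. So let $C\to X$ be a map from a smooth, geometrically connected curve over such an extension $K'$.

Choose a system of teeth over $\bar K$. Each tooth moves in a family parametrized by a scheme $Y_i$ that is smooth over $C$. As $K'$ is perfect, the closed points of $Y_i$ that have the same residue field as their image in $C$ are dense; see \cite{Po} or \cite[Sec.9]{KT}. Since goodness is open, we can move the teeth to such points, with distinct images in $C$. All conjugates of these teeth are then attached at distinct points, so together they give a good comb over $K'$. The cycle of $C$ is the cycle of this comb minus the norms of the teeth.
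\end{proof}

\section{Gluing of torsors}\label{glue.sec}

\begin{defn}
An \emph{additive extension} of $\cL$ is a torsor $\cL^+$ on $\fM$, whose restriction to $\fG$ is isomorphic to $\cL$, together with an isomorphism
\[
\mu:\cL^+(f)+\cL^+(f')\to\cL^+(f\vee f')\quad\text{on }\cC\times_X\cC.
\]
We require that $\mu$ be symmetric in $f,f'$, and associative on chains.

The difference of additive extensions for $\chi_1$ and $\chi_2$ is one for $\chi_1-\chi_2$.
\end{defn}

\begin{prop}\label{ext.prop}
Additive extensions exist.
\end{prop}

\begin{proof}
First we construct $\mu$ for good maps. Choose isomorphisms $\mu_{\alpha\beta}$ as in (\ref{L.lem}.2). Since $S_{\alpha\beta}$ is connected, each is unique up to a constant in $\Lambda$.

For $\alpha\neq\beta$ we may take $\mu_{\beta\alpha}$ to be the transpose of $\mu_{\alpha\beta}$. The difference between $\mu_{\alpha\alpha}$ and its transpose is a constant. At a diagonal point it is the action of the involution of $f\vee f$, which is 0 by (\ref{L.lem}.3). So $\mu$ is symmetric.

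The stack of chains $\alpha_1\times_X\beta_2\times_X\gamma_1$ is smooth over $\beta_2$ with geometrically irreducible generic fiber, hence irreducible. On the open substack where $f_1\vee f_2$, $f_2\vee f_3$ and the whole chain are free, the difference
\[
a(\alpha,\beta,\gamma):=\mu\circ(\mu+1)-\mu\circ(1+\mu)
\]
is therefore a constant in $\Lambda$. It satisfies
\begin{gather*}
a(\alpha,\beta,\gamma)+a(\alpha,\beta+\gamma,\delta)+a(\beta,\gamma,\delta)
=a(\alpha+\beta,\gamma,\delta)+a(\alpha,\beta,\gamma+\delta),\\
a(\alpha,\beta,\gamma)+a(\gamma,\beta,\alpha)=0,\qquad
a(\alpha,\beta,\gamma)+a(\beta,\gamma,\alpha)+a(\gamma,\alpha,\beta)=0.
\end{gather*}
The first identity comes from a chain of four maps, the second from reversing a chain. For the third, attach $f_1,f_2,f_3$ to a contracted $\p^1$. This map is free by (\ref{glue.free.lem}), and it is a chain with any of the $f_i$ in the middle. If $t_i$ is the isomorphism obtained by adding $f_i$ last, then the three terms are $t_3-t_1$, $t_1-t_2$ and $t_2-t_3$.

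These identities give the pentagon and hexagon axioms for a symmetric monoidal groupoid with objects $\Pi\sqcup\{0\}$, automorphism groups $\Lambda$, associator $a$ and trivial symmetry. The fundamental groupoid of its group completion is a Picard category. Its $\pi_1$ is the colimit of the automorphism groups, which is $\Lambda$ \cite[IV.4.8.1]{We}. It is strictly commutative, so it comes from a two-term complex of abelian groups \cite[1.4]{De}. Such a complex splits in the derived category. We get a symmetric monoidal functor to the category of $\Lambda$-torsors that is the identity on $\Lambda$. That is, there is a symmetric function $b:\Pi^2\to\Lambda$ with
\[
a(\alpha,\beta,\gamma)=b(\alpha,\beta)+b(\alpha+\beta,\gamma)-b(\beta,\gamma)-b(\alpha,\beta+\gamma).
\]
After replacing $\mu$ by $\mu-b$, it is symmetric and associative.

Now let $f$ be any family in $\fM$. For a system of teeth $\mathbf t$, set
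\[
\cL^+_{\mathbf t}(f)=\cL(f\vee\mathbf t)-\textstyle\sum_{t\in\mathbf t}\cL(t).
\]
If $\mathbf t\subset\mathbf t'$, then adding the extra teeth one at a time gives an isomorphism $\cL^+_{\mathbf t}\cong\cL^+_{\mathbf t'}$. The order does not matter, by associativity for the chains $t\vee(f\vee\mathbf t)\vee t'$. We compare disjoint systems through their union, and arbitrary ones through a third system disjoint from both. Passing to a fourth system shows that the comparison is independent of the third, and is transitive. By (\ref{system.say}) and \'etale descent we get a torsor $\cL^+$ on $\fM$. Over $\fG$ we can use the empty system, so $\cL^+$ extends $\cL$.

Given $(f,q)$ and $(f',q')$, use (\ref{teeth.lem}) to choose systems $\mathbf t,\mathbf t'$ away from $q,q'$ such that $(f\vee\mathbf t)\vee(f'\vee\mathbf t')$ is also good. Then $\mu$ for these combs defines $\mu$ for $f,f'$. By associativity it is unchanged if we add a tooth, so it is well defined. Symmetry and associativity can be checked after adding enough teeth to make all the maps involved good.
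\end{proof}

\section{Connectedness of the boundary}\label{conn.sec}

\begin{defn}\label{T.defn}
Fix an elliptic curve $E$ over $k$. Let $\fT$ consist of the constant maps from $E$, and of those stable maps $C\to X$ such that
\begin{enumerate}
\item the dual graph of $C$ is a tree,
\item every component of $C$ is isomorphic to $\p^1$ or to $E$, and
\item every component has horizontal degree $\leq1$.
\end{enumerate}
These conditions define a closed substack of the stack of stable maps.

The \emph{size} of a map is its genus plus its degree in $\p^r$. Let $\fT_m$ be the part of size $m$, and $\partial\fT_m$ the closed locus of reducible curves. Gluing two members of $\fT$ gives a member of $\fT$. Cutting a member at any node exhibits it as such a gluing, with pieces of smaller size.
\end{defn}

\begin{prop}\label{conn.prop}
There is an $m_0$ with the following property. If $m>m_0$ and $M\to\fT_m$ is finite and \'etale, with $M$ connected and nonempty, then the preimage $\partial M$ of $\partial\fT_m$ is connected and nonempty.
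\end{prop}

We recall two tools before the proof.

\begin{say}[Quasi-maps]\label{qmap.say}
This construction goes back to \cite{Gi}. Let $\Gamma$ be a smooth, projective curve, and let $C$ be $\Gamma$ with rational trees attached at points $z_i$. Let $h:C\to\p^s$ have degree $e_i$ on the tree at $z_i$. Its \emph{quasi-map} is the line bundle
\[
L=h^*\cO(1)|_\Gamma\bigl(\textstyle\sum e_iz_i\bigr),
\]
with the $s+1$ coordinate sections, up to a scalar. Their base divisor is $\sum e_iz_i$.

Suppose that we have a family of these over a normal base $Y$, with smooth generic fiber and contraction $c$ to $\Gamma\times Y$. Then the quasi-maps form an algebraic family. Indeed, $\det Rc_*h^*\cO(1)$ restricts to $L$ on every fiber. The sections extend to it, since $c$ is an isomorphism outside a subset of $\Gamma\times Y$ that has codimension $\geq2$ and is finite over $Y$.
\end{say}

\begin{say}[Bertini's theorem]\label{bertini.say}
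Let $Y\to U$ be a proper surjection of normal varieties with geometrically irreducible generic fiber. Let $q:Y\to P$ be a $U$-morphism to a projective bundle, and $P'\subset P$ a linear subbundle of codimension $c$. If the image of the generic fiber has dimension $>c$, then $q^{-1}(P')$ is connected and nonempty.

To see this, let $G\to U$ be the Grassmannian of codimension $c$ subspaces. The incidence variety in $Y\times_UG$ is irreducible and proper over $G$. Its generic fiber is geometrically irreducible by \cite[6.10]{Jo}. As $G$ is normal, all fibers are connected. Hence $q^{-1}(P')\to U$ is a proper surjection with connected fibers.
\end{say}

\begin{say}[Proof of Proposition~\ref{conn.prop}]
The genus $g$, the degree $d$ and the horizontal degree are constant on $M$. If the genus or the horizontal degree is $\geq2$, then $\partial M=M$. So assume that both are $\leq1$, and set $\Gamma=\p^1$ or $\Gamma=E$ accordingly.

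\medskip
\emph{Claim.} Let $Z\subset M$ be irreducible and closed, with $\dim Z>3n+r+1$. Then $\partial Z:=Z\cap\partial M$ is connected and nonempty.
\medskip

We may assume that $Z\not\subset\partial M$. Add 3 marked points if $g=0$, and 1 marked point if $g=1$. This gives an irreducible, proper stack over $Z$. Choose a generically finite surjection onto it from a normal, projective variety $Y$, over which the stabilized pointed curve is the constant family $(\p^1,0,1,\infty)$, respectively $(E,0)$.

If $g=0$, replace $Y$ by the open subset where the marked points have distinct images in $X$. It is proper over the complement of the diagonals in $X^3$; let $Y\to U$ be the Stein factorization. If $g=1$, let $Y\to U$ be the Stein factorization of the map $Y\to\Pic^d(E)$ given by (\ref{qmap.say}).

The quasi-maps to $\p^r$ give a generically finite $U$-morphism from $Y$ to a projective bundle. The fibers of $Y\to U$ have dimension $>r+1$. Having a base point at $0\in\Gamma$ is a linear condition of codimension $r+1$. By (\ref{bertini.say}), the locus $D\subset Y$ where a tree of positive degree is attached at $0$ is connected and nonempty.

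It remains to see that the image of $D$ is $\partial Z$. For $g=1$ this holds because a reducible stable map has a nonconstant rational component, on which we can put the marking. Let $g=0$. A reducible stable map has two nonconstant components. Put the first marking on one of them and the other two markings on the other; this gives a point of $D$. Conversely, if a point of $D$ had only one nonconstant component, then that component would lie in the tree at $0$. The other two markings would have the same image, which we excluded. This proves the Claim.

Up to nilpotents, $M\setminus\partial M$ is \'etale over $[\Hom(\Gamma,X)/\Aut\Gamma]$. Let $H$ be its pull-back to $\Hom(\Gamma,X)$. The completion of $H$ at a map $f$ is defined by $h^1(f^*T_X)$ equations in $h^0(f^*T_X)$ variables \cite[I.2, II.1]{Ko96}. The difference of these numbers is
\[
\nu=-\deg f^*K_X+n(1-g).
\]
Since $-K_X$ is $\pi$-ample and the horizontal degree is $\leq1$, we have $\nu\geq\epsilon d-c$ for constants $\epsilon>0$ and $c$. Choose $m_0$ such that $\nu-4>3n+r+1$ whenever $m>m_0$.

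Every component of $H$ has dimension $\geq\nu$. By Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}, any two components through $f$ are joined by a sequence of components whose consecutive intersections have dimension $\geq\nu-1$. Passing from $H$ to $M$ lowers dimensions by at most 3. So the Claim applies to the closures of the images of these components, and of a largest component of each of these intersections.

Thus every irreducible component of $M$ has connected, nonempty boundary. If two components meet outside $\partial M$, then the above sequence connects their boundaries inside $\partial M$. If they meet in $\partial M$, then their boundaries meet. Since $M$ is connected, so is $\partial M$. \qed
\end{say}

\section{Trivializing the torsors}\label{triv.sec}

\begin{prop}\label{T.prop}
The characters $\chi$ that have an additive extension which is trivial as a torsor on $\fT$ form a subgroup of finite index in $\Hom(\CH_1(X_\F),\Lambda)$.
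\end{prop}

\begin{proof}
Each $\fT_m$ admits a proper surjection from a projective scheme, so $H^1(\fT_m,\Lambda)$ is finite, also for $\ell=p$. The stack of pairs of pointed members of $\fT$ of total size $m$ has finitely many connected components. So, up to isomorphism, there are only finitely many possibilities for the restriction of $(\cL^+,\mu)$ to members of $\fT$, and gluings, of size $\leq m_0$.

Choose an additive extension for every character. If two of them have isomorphic restrictions, then their difference has a section $s$ over $\fT_{\leq m_0}$ such that
\[
s(f\vee f')=\mu\bigl(s(f),s(f')\bigr).
\tag{\thethm.1}\label{mult.eq}
\]
It is enough to extend such an $s$ to all of $\fT$, preserving \eqref{mult.eq}.

Assume that this is done in sizes $<m$. The gluing morphism onto $\partial\fT_m$ is proper and surjective, and the right side of \eqref{mult.eq} is a section of the pull-back of $\cL^+$. It descends if its value at each geometric point is independent of the node where we cut, and of the order of the pieces. The order is irrelevant by symmetry. Two distinct nodes exhibit the curve as a chain of three members of $\fT$, and the two values agree by induction and associativity. So we have $s$ on $\partial\fT_m$.

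Let $M$ be a connected component of $\fT_m$, and $M'\to M$ the total space of $\cL^+$. By (\ref{conn.prop}), $\partial M$ is connected, so $\partial M'$ has $\ell$ connected components. By (\ref{conn.prop}) again, so has $M'$. Thus the torsor is trivial on $M$, and $s$ extends.
\end{proof}

\begin{defn}\label{dom.defn}
Let $\sigma\in\Pi$ have genus $g$ and horizontal degree $e\geq2g+1$. We call it \emph{dominant} if $f\mapsto\pi\circ f$ dominates the stack of degree $e$ maps from smooth genus $g$ curves to $\p^1$. The latter is irreducible, being open in a projective bundle over the universal Picard variety.

Any $\sigma$ with $e\geq 2g+1$ becomes dominant after adding free components of rational curves contained in the fibers of $\pi$. Indeed, $\pi$ is smooth outside a subset of codimension $\geq2$ by (\ref{fib.defn}.2--3). Since $\sigma_1\to X$ is smooth, a general $f:\Gamma\to X$ in $\sigma$ avoids this subset. Apply (\ref{rat.say}.1) to the smooth locus of $X\times_{\p^1}\Gamma\to\Gamma$. We get a map $f'$ with $H^1(f'^*T_{X/\p^1})=0$, and composition with $\pi$ is smooth at $f'$.
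\end{defn}

\begin{say}[Degenerating the map to the line]\label{line.say}
Let $\sigma$ be dominant, of degree $d$. Fix $m=2g+3$, let $K$ be the function field of $\Mb_{g,m}$ and $\Gamma/K$ the generic curve. Let $N\subset\sigma_m$ be the smooth, open substack where the markings are distinct smooth points of the unpointed curve.

The curves in $N_K$ consist of $\Gamma$ and rational trees. Applying (\ref{qmap.say}) to $\pi\circ f$ gives $N_K\to\Pic^e(\Gamma)$. Let $K'$ be the function field of $\Pic^e(\Gamma)$, let $\Omega$ be its algebraic closure, and let $L$ be the corresponding line bundle on $\Gamma_\Omega$. Write $N_{K'}$ and $N_\Omega$ for the generic and geometric generic fibers.

Let $\fV\subset\Mb_{g,m}(X,d)$ be the closed substack where every component has horizontal degree $\leq1$. Let $Z$ be the closure of an irreducible component of $N_\Omega$ in the fiber of $\Mb_{g,m}(X,d)$ over $\Gamma_\Omega$.

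\medskip
\emph{Claim \ref{line.say}.1.} There is a nonempty, closed subset $\Phi\subset Z$, contained in $\fV$, whose preimage in every irreducible, finite \'etale cover of $Z$ is connected.
\medskip

Choose $u\in H^0(\Gamma_\Omega,L)$ with simple zeros. Let $\Phi$ be the set of points whose quasi-map lies on the line
\[
\{(au,bu):(a{:}b)\in\p^1\}\subset\p\bigl(H^0(\Gamma_\Omega,L)^{\oplus2}\bigr).
\]
For such a point, $\Gamma$ has horizontal degree 0, and every attached tree has horizontal degree $\leq1$. So $\Phi\subset\fV$.

Given an irreducible cover of $Z$, choose a surjection onto it from a normal, projective variety $Y$. Since $\sigma$ is dominant, $Y$ maps onto the above projective space. By (\ref{bertini.say}), the preimage of the line in $Y$ is connected and nonempty. Its image is the preimage of $\Phi$. \qed

\medskip
Let $\Gamma_0\in\Mb_{g,m}(k)$ be a tree of copies of $E$ and of $\p^1$. Note that, after forgetting the markings, the fiber of $\fV$ over $\Gamma_0$ maps to $\fT$.
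\end{say}

\begin{prop}\label{G.prop}
If an additive extension $\cL^+$ is trivial on $\fT$, then $\cL$ is trivial on $\fG$.
\end{prop}

\begin{proof}
Let $\alpha\in\Pi$ have genus $g$. Take the constant map from a smooth genus $g$ curve to $x$, and attach a system of teeth. The same teeth work for a general curve and general attaching points. Attach also $2g+1$ copies of the section in (\ref{rat.say}.2). Let $\sigma_0$ be the good component containing these combs.

By (\ref{genus.prop}) and (\ref{dom.defn}), there are $\beta,\beta'\in\Pi$ of genus 0 such that
\[
\sigma:=\alpha+\beta=\sigma_0+\beta'
\]
is dominant. By (\ref{L.lem}) it is enough to show that $\cL$ is trivial on $\sigma$. We use the notation of (\ref{line.say}).

Add to the above combs one more fixed tooth, a member of $\beta'$ through $x$. Letting all attaching points move on $\Gamma$, we get a morphism
\[
Y\to N_K,\quad\text{where}\quad Y\subset\Gamma^j\times\operatorname{Sym}^{2g+1}\Gamma
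\]
is dense and open. The last factor records the positions of the sections. These have horizontal degree 1, so $Y$ is open in a projective bundle over $\Gamma^j\times\Pic^e(\Gamma)$. Thus $Y_{K'}$ is geometrically irreducible, and so is $N_{K'}$ by (\ref{conv.say}.1). The image cycle is constant in this family, so $\cL$ is trivial on $Y$ by (\ref{cft.say}).

Next, $\cL^+$ is trivial on the fiber of $\fV\to\Mb_{g,m}$ over $\Gamma_0$. For a proper stack with finite diagonal over a complete DVR, the connected components correspond to those of the closed fiber. Applying this to the total space of the torsor shows that $\cL^+$ is trivial on the geometric generic fiber of $\fV$, hence on $\Phi$.

If $\cL$ were nontrivial on $N_\Omega$, then the total space of $\cL^+|_Z$ would be irreducible, because $\ell$ is prime and $N_\Omega$ is geometrically unibranch. But the preimage of $\Phi$ in it is disconnected, contradicting (\ref{line.say}.1).

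So $\cL$ is trivial on $N_\Omega$, and $\cL|_{N_{K'}}$ is pulled back from a torsor over $K'$. That torsor becomes trivial on $Y_{K'}$, hence is trivial. Therefore $\cL$ is trivial on $N$, and on $\sigma$ by (\ref{conv.say}.2).
\end{proof}

\section{Proof of Theorems~\ref{fano.thm} and \ref{fib.thm}}

\begin{lem}\label{B1.lem}
$B_1(X_\F)$ is finitely generated.
\end{lem}

\begin{proof}
By \eqref{kt.eq} it is enough to treat $B_1(X_k)$. By (\ref{conn.prop}), every member of $\fT$ of size $>m_0$ deforms to a reducible one. So the members of $\fT$ generate a finitely generated subgroup $B\subset B_1(X_k)$.

Let $\sigma$ be dominant. By (\ref{line.say}.1), the intersection of $\fV$ with the closure of $\sigma_m$ dominates $\Mb_{g,m}$. Being proper, it has a point over $\Gamma_0$. Thus the class of $\sigma$ is in $B$.

Every good component becomes dominant after adding sections and rational curves in fibers, and these are in $\fT$. Finally, good maps generate $B_1(X_k)$ by (\ref{teeth.lem}). So $B=B_1(X_k)$.
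\end{proof}

\begin{say}[Proof of Theorem~\ref{fib.thm}]
We now work over $\F$. By (\ref{T.prop}), (\ref{G.prop}) and (\ref{alg.lem}), a finite index subgroup of $\Hom(\CH_1(X),\mathbb Z/\ell)$ is contained in $\Hom(B_1(X),\mathbb Z/\ell)$. The latter is finite by (\ref{B1.lem}). Hence $\CH_1(X)/\ell$ is finite for every prime $\ell$.

Since $X$ is rationally connected, the argument of \cite{BS}, combined with alterations \cite{dJ}, gives an integer $N>0$ and a decomposition
\[
N\Delta_X=X\times z+(j\times1)_*\Xi\quad\text{in }\CH_n(X\times X).
\]
Here $z$ is a 0-cycle, $j:D\to X$ is a morphism from a smooth, projective scheme of pure dimension $n-1$, and $\Xi\in\CH_n(D\times X)$. Thus $N\gamma=\Xi_*j^*\gamma$ for every $\gamma\in\CH_1(X)$.

The group $\CH_0(D)$ is finitely generated by \cite{KaS}. The quotient $\CH_1(X)/\Xi_*\CH_0(D)$ is killed by $N$ and is finite modulo every prime, so it is finite. Therefore $\CH_1(X)$ is finitely generated. \qed
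\end{say}

\begin{say}[Proof of Theorem~\ref{fano.thm} and Corollary~\ref{a0.cor}]
If $X$ is a positive dimensional src Fano variety, then $X\times\p^1\to\p^1$ is a Fano fibration, and $\CH_1(X)$ is a quotient of $\CH_1(X\times\p^1)$.

If $V$ is the generic fiber of a Fano fibration $X\to\p^1$, then $\CH_0(V)$ is a quotient of $\CH_1(X)$, hence finitely generated. Since $V$ is rationally connected, $A_0(V)$ is a torsion group. So it is finite. \qed
\end{say}

\end{document}
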